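\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\bmu}{\bar\mu}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}
\title[MME for non-monotone factors]{Measures of maximal entropy for non-monotone factors of surface diffeomorphisms}
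\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a transitive surface homeomorphism with positive entropy has at most one measure of maximal entropy if it is a topological factor of a $C^{1+\alpha}$ surface diffeomorphism. This measure is Bernoulli up to a period. Nothing is assumed about the semiconjugacy, whose fibres may be Cantor sets carrying entropy. The result also holds for transitive monotone factors of such homeomorphisms, in particular for the essential factor of Garc\'ia-Sassi \& Tal. We obtain existence under additional hypotheses, and we show that uniqueness fails for general factors.
\end{abstract}
\maketitle

\section{Introduction}

Uniqueness of the measure of maximal entropy does not pass to topological factors. Crovisier, Garc\'ia-Sassi, Lima \& Tal \cite{CGLT} found a setting where it does hold downstairs: a transitive factor of a $C^\infty$ surface diffeomorphism, with positive entropy, has exactly one such measure provided that the fibres of the semiconjugacy are connected. Their proof uses connectedness to show that typical fibres are points, and infinite smoothness to place all the relevant measures in one homoclinic class.

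We show that uniqueness needs only a H\"older derivative, and that it needs no hypothesis on the fibres when the factor is a surface. In this generality the problem cannot be transferred to the diffeomorphism by an isomorphism. There are semiconjugacies between sphere homeomorphisms whose typical fibres are Cantor sets with positive entropy (Section~\ref{sec:examples}). We use the planar topology of the factor instead.

Surfaces are closed and connected. Semiconjugacies are continuous and onto, and are \emph{monotone} if their fibres are connected. MME stands for invariant probability measure of maximal entropy. A system is \emph{Bernoulli up to a period} if it is isomorphic to a Bernoulli shift times a finite cycle. For a diffeomorphism $f$ we put $\lambda(f)=\lim\frac1n\log\|Df^n\|_\infty$ and $\lambda_{\min}(f)=\min\{\lambda(f),\lambda(f^{-1})\}$.

Let $F$ be a homeomorphism of an orientable surface of genus at least one, isotopic to a pseudo-Anosov map relative to a finite set. Its \emph{essential factor} \cite{GT} is the monotone factor obtained by collapsing the maximal continua whose iterates have bounded diameter in the universal cover.

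\begin{mainthm}[\bf MME for the essential factor]\label{thm:A}
Let $g$ be the essential factor of $F$. Suppose that $F$ is a $C^{1+\alpha}$ diffeomorphism, or merely a topological factor of a $C^{1+\alpha}$ surface diffeomorphism. Then $g$ has at most one MME. When it exists, it is Bernoulli and fully supported. It exists if $F$ is a $C^r$ diffeomorphism, $1<r\le\infty$, and $\htop(g)>\lambda_{\min}(F)/r$.
\end{mainthm}

This follows from a statement with no condition on the isotopy class. Consider homeomorphisms $f,F,g$ and semiconjugacies
\[
(S,f)\xrightarrow{\ \pi\ }(Z,F)\xrightarrow{\ \rho\ }(Y,g),\qquad \Pi=\rho\circ\pi,
\]
where $S$ and $Z$ are surfaces, $Y$ is a compact metric space, $\rho$ is monotone and $\pi$ is \emph{arbitrary}. Taking $\pi=\mathrm{Id}$ gives all monotone factors of $f$. Taking $\rho=\mathrm{Id}$ gives all factors of $f$ that are surface homeomorphisms.

\begin{mainthm}[\bf Factors through a surface]\label{thm:B}
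Suppose that $f$ is a $C^{1+\alpha}$ diffeomorphism and $\htop(g)>0$.
\begin{enumerate}[\rm(1)]
\item $g$ has at most countably many ergodic MMEs, and each is Bernoulli up to a period.
\item If $g$ is transitive, it has at most one MME. Its support contains the support of every ergodic measure of positive entropy.
\item If all positive powers of $g$ are transitive, this MME is Bernoulli.
\item The MME exists if $g$ is transitive, $f$ is $C^r$ with $1<r\le\infty$ and $\htop(g)>\lambda_{\min}(f)/r$, and each fibre of $\Pi$ has at most countably many components.
\end{enumerate}
\end{mainthm}

For $r=\infty$ and $\pi=\mathrm{Id}$ we recover the existence, uniqueness, Bernoulli and full support statements of \cite{CGLT}. The intermediate surface cannot be dispensed with: a mixing factor of a $C^\infty$ sphere diffeomorphism can have several MMEs (Proposition~\ref{prop:two}). One question is left open. We do not know whether the condition on the fibres can be removed from (4), even for $r=\infty$.

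\subsection{Origins and related results}
When $g=f$, item (1) is due to Sarig \cite{S1,S2}. In that case uniqueness is due to Buzzi, Crovisier \& Sarig \cite{BCS} for $C^\infty$ maps, and to Lin \& Tian \cite{LT} for $C^{1+\alpha}$ maps. We take from \cite{LT} the use of topological passages between rectangles, and the idea of gaining entropy by varying the time at which an orbit switches from one measure to another. Those papers and \cite{CGLT} rely on quadrilaterals with stable and unstable sides, as we do. Item (4) is a combination of \cite{CGLT}, \cite{BCS} and Burguet's theorem \cite{Bu}. Boyle \& Buzzi \cite{BB} showed that factors of mixing subshifts of finite type can have uncountably many ergodic MMEs, and our counterexample is in their spirit. The main new ingredient is Proposition~\ref{prop:cross}.

\subsection{Outline of the argument}
By Moore's triod theorem, typical Pesin manifolds are mapped by $\pi$ onto arcs. These arcs could a priori form nested pleats, so that a stable arc and an unstable arc meet in a Cantor set. This would hide entropy below every scale. In Section~\ref{sec:arcs} we exclude it, using the continuity of $\pi$ on the whole of the thin rectangles given by Pesin theory (Section~\ref{sec:boxes}). In Section~\ref{sec:B} we deduce that an MME produces at least $ce^{n\htop(g)}$ rectangles of length $n$ with disjoint images, and that it has a product structure. The count gives uniqueness, and the product structure gives the Bernoulli property. Section~\ref{sec:A} treats the essential factor, and Section~\ref{sec:examples} contains the examples.

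\section{Hyperbolic measures and boxes}\label{sec:boxes}

We keep the setting of Theorem~\ref{thm:B}. Let $L$ be a Lipschitz constant of $f^{\pm1}$. The letter $C$ denotes constants that may change from line to line. Measures are completed, and invariant null sets are discarded without comment.

The \emph{stable set} of a point consists of the points forward asymptotic to it. A stable set is null for any non-atomic invariant measure. Otherwise, Poincar\'e recurrence for the product map would give a recurrent pair of distinct asymptotic points. The same holds for unstable sets.

In $[-1,1]^2$, horizontal and vertical graphs are graphs over $[-1,1]$ with slope at most $1/10$, and cones have the same aperture. We use Katok's rectangles in the following form; see \cite{K} and \cite[Theorem S.4.16 and its proof]{KM}.

\begin{theorem}\label{thm:box}
Let $\mu$ be ergodic for $f$ with positive entropy, let $\mu(E)>0$ and $\varepsilon>0$. There are a smoothly embedded square $B\simeq[-1,1]^2$, a set $\Lambda\subset E\cap[-\frac12,\frac12]^2$ of positive measure and $\chi>0$ with the following properties. If $x,f^nx\in\Lambda$ and $n\ge1$, let $R_n(x)$ be the component of $B\cap f^{-n}B$ containing $x$.
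\begin{enumerate}[\rm(1)]
\item $R_n(x)$ is the strip between two vertical graphs, which $f^n$ maps into the two vertical sides of $B$. Its image is the strip between two horizontal graphs.
\item On $R_n(x)$, $Df^n$ preserves the horizontal cone and expands it by $e^{\chi n}$. Its inverse does the same to the vertical cone.
\item $\diam f^kR_n(x)<\varepsilon$ for $0\le k\le n$.
\end{enumerate}
\end{theorem}

We call $(B,\Lambda)$ a \emph{box} of size $\varepsilon$ and $R_n(x)$ a \emph{branch}. Branches concatenate at intermediate returns. The width of $R_n(x)$ and the height of its image are at most $Ce^{-\chi n}$. By the ergodic theorem, the gap between consecutive visits to a set of positive measure, near time $n$, is $o(|n|)$. The \emph{plaques}
\[
V^s(x)=\bigcap_j R_j(x),\qquad V^u(x)=\bigcap_i f^iR_i(f^{-i}x),
\]
with intersections taken over return times, are local Pesin manifolds. They are vertical and horizontal graphs, whose diameters tend to zero under forward and backward iteration respectively. Two plaques of the same type are equal or disjoint. Each branch contains a periodic saddle, so each plaque is a limit of graphs contained in invariant manifolds of saddles.

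Let $\cP$ be the partition formed by $S\setminus\Lambda$ and by the subsets of $\Lambda$ with a given first return time and a given first branch. There are at most $CL^n$ branches of length $n$, so $\cP$ has finite entropy. Put $\cP^+=\cP_0^\infty$ and $\cP^-=\cP_{-\infty}^{-1}$, with conditional measures $\mu_x^\pm$. For $x\in\Lambda$ we have $\cP^+(x)\subset V^s(x)$ and $\cP^-(x)\subset V^u(x)$, so $\cP$ is a generator. For return times $-i<0<j$, write $[x]_j=\cP_0^{j-1}(x)$ and $[x]_{-i}=\cP_{-i}^{-1}(x)$.

\begin{lemma}\label{lem:spread}
Suppose that $\bmu=\pi_*\mu$ has positive entropy.
\begin{enumerate}[\rm(1)]
\item For each finite partition $\cQ$ of $S$, $\liminf-\frac1n\log\mu^-_x(\cQ_0^{n-1}(x))\ge h_\mu(f,\cQ)$ a.e.
\item There are sets $G$ of measure arbitrarily close to $1$, and for each of them constants $\delta,c,C>0$, such that for a.e.\ $x$, all $z\in Z$ and all $n$,
\[
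\mu_x^\mp\big(G\cap\pi^{-1}B_n^\pm(z)\big)\le Ce^{-cn},\qquad B_n^\pm(z)=\{z':d(F^{\pm t}z,F^{\pm t}z')<\delta\text{ for }0\le t<n\}.
\]
In particular the measures $\pi_*\mu^\pm_x$ are non-atomic.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $Q_n$ and $Q_n'$ be the atoms of $x$ in $\cQ_0^{n-1}$ and $(\cP\vee\cQ)_0^{n-1}$. Birkhoff's theorem gives $\mu_x^-(Q_n')\le\mu_x^-(\cP_0^{n-1}(x))=e^{-nh_\mu(f)+o(n)}$. The Shannon--McMillan--Breiman theorem gives $\mu(Q'_n)=e^{-nh_\mu(f)+o(n)}$. The function
\[
\frac{\mu(Q_n')}{\mu(Q_n)}\cdot\frac{\mu_x^-(Q_n)}{\mu_x^-(Q_n')}
\]
has integral at most $1$, so almost surely it is eventually at most $n^2$. Hence $\mu_x^-(Q_n)\le e^{o(n)}\mu(Q_n)$.

(2) Take a finite partition of $Z$ with null boundaries and dynamical entropy $3c>0$. Given $\gamma>0$, choose $\delta$ so that the $2\delta$-neighbourhood of the boundaries has measure less than $\gamma$. By (1) and Egorov's theorem, on a large set $G$ the cylinders of length $n$ have conditional measure at most $Ce^{-2cn}$, and orbits visit that neighbourhood at most $\gamma n+C$ times before time $n$. For small $\gamma$, the points of $G\cap\pi^{-1}B_n^+(z)$ therefore lie in at most $Ce^{cn}$ cylinders. Reverse time for the other estimate.
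\end{proof}

We shall repeatedly use an elementary fact. For a finite measure $m$, a measurable real function $\psi$ and $t>0$,
\begin{equation}\label{eq:quant}
m\big\{x:\ m\{\psi\ge\psi(x)\}<t\big\}\le t.
\end{equation}

\section{Stable and unstable arcs in the factor}\label{sec:arcs}

In this section $\mu$ is ergodic and $\bmu=\pi_*\mu$ has positive entropy. A \emph{cross-cut} of an open disc $D$ is an open arc in $D$ whose closure is an arc with endpoints on $\partial D$. A \emph{triod} is a copy of the letter Y. By Moore's theorem \cite{M}, a family of disjoint triods in a surface is countable.

\begin{lemma}\label{lem:arcs}
Let $\mu(E_0)>0$. There are an arbitrarily small disc $D\subset Z$, a compact set $E\subset E_0$ of positive measure, and cross-cuts $s(x),u(x)$ of $D$ for $x\in E$, such that:
\begin{enumerate}[\rm(a)]
\item The stable set of $\pi x$ contains no triod, and $s(x)$ is the path component of $\pi x$ in its intersection with $D$. Two fixed points of $D$ are separated by all the $s(x)$. The same holds for $u(x)$ and unstable sets.
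\item The closures of $s(x)$ and $u(x)$ have injective parametrizations by $[0,1]$ that depend continuously on $x$.
\item $\diam F^ns(x)\to0$ and $\diam F^{-n}u(x)\to0$ as $n\to+\infty$, uniformly on $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a box with $\Lambda\subset E_0$. Only countably many stable sets contain a triod, and they are null. So for a.e.\ $x\in\Lambda$ the Peano continuum $\pi V^s(x)$ is a point, an arc or a circle. It is constant on $\cP^+(x)$, and $\pi_*\mu_x^+$ is non-atomic. Thus it is not a point, and $\pi x$ is not an endpoint of it. For every small disc $D\ni\pi x$ from a countable base of round discs, the component $s(x)$ of $\pi x$ in $D\cap\pi V^s(x)$ is a cross-cut. A path leaving $s(x)$ inside $D$ and inside the stable set would create a triod. The same applies to $u(x)$. On a subset of positive measure, the disc and the separated points can be chosen independently of $x$. Measurable selection and the theorems of Lusin and Egorov give (b) and (c).
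\end{proof}

By (a), distinct cross-cuts $s(x)$ are disjoint and linearly ordered, from \emph{left} to \emph{right}. The order is induced by a measurable function, the area of the left side, so \eqref{eq:quant} applies to it. Likewise for the $u(x)$. By (b) and compactness, two nearby points of one of these arcs bound a small subarc, uniformly on $E$.

\begin{proposition}\label{prop:cross}
For a set of $x\in E$ of positive measure, $\pi x$ is isolated in $s(x)\cap u(x)$, and at this point $u(x)$ passes from one side of $s(x)$ to the other.
\end{proposition}

\subsection{Rows, columns and levels}
Take a box with $\Lambda\subset E$ and $\pi(B)\subset D$. For $x\in\Lambda$, the sets $\pi V^s(x)\subset s(x)$ and $\pi V^u(x)\subset u(x)$ are arcs, and as above $\pi x$ is not an endpoint of either. Choose $G\subset\Lambda$ of positive measure that satisfies Lemma~\ref{lem:spread}(2), and on which the endpoints of $\pi V^u(x)$ are at distance at least $r_0>0$ from $\pi x$.

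Fix a typical $x\in G$ and put $y=\pi x$. A time $j$ is \emph{good} if $f^jx\in G$. For good $j>0$, let $j'$ be the first good time after $j+\sqrt j$. Then $j'-j=o(j)$. Write $R_j=R_j(x)$ and
\[
\gamma_j=\pi\big(V^u(x)\cap R_j\big)=F^{-j}\pi V^u(f^jx),\qquad \cS_j=\{s(x'):x'\in[x]_j\}.
\]
The arcs $\gamma_j$ decrease to $y$, and $\gamma_j$ meets every member of $\cS_j$.

The \emph{column} over $t\in[-1,1]$ is $R_j\cap f^{-j}(\{t\}\times[-1,1])$. A \emph{row} is a curve in $R_j$ that meets each column once; it is parametrized by $t$. For $x'\in\cP^+(x)$, the \emph{row of $x'$} is $V^u(x')\cap R_j$. For a good time $-i\le0$, put $R_{i,j}=f^iR_{i+j}(f^{-i}x)\subset R_j$. This set contains the row of each $x'\in\cP^+(x)\cap[x]_{-i}$, and it meets each column in an arc of diameter at most $Ce^{-\chi i}$. It is the union of the \emph{$i$-short rows}, which are the images under $f^i$ of the horizontal segments across $R_{i+j}(f^{-i}x)$. These segments have length at most $Ce^{-\chi(i+j)}$.

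Let $w_j$ be the smallest subarc of $\gamma_j$ that contains its intersections with all members of $\cS_{j'}$. Let $\Xi_j$ be the union of $w_j$ and those members. It is connected and contains $y$. Since $\diam f^jR_{j'}\to0$, properties (b) and (c) give
\begin{equation}\label{eq:small}
\diam F^j\Xi_j\to0.
\end{equation}

Let $k$ be a large good time. Suppose that $\diam F^{k+t}X<\delta/2$ for $0\le t<n$. By (c), Lemma~\ref{lem:spread}(2) and the $f^{-k}\cP^-$-measurability of $[x]_k$,
\begin{equation}\label{eq:mass}
\mu\{x'\in[x]_k\cap f^{-k}G:\ s(x')\cap X\ne\emptyset\}\le Ce^{-cn}\mu([x]_k).
\end{equation}
Let $M_k^+$ be the set of $x'\in[x]_k\cap f^{-k}G$ with $s(x')$ equal to or right of $s(x)$. Define $M_k^-$ likewise on the left. By \eqref{eq:quant} and the Borel--Cantelli lemma, $\mu(M_k^\pm)\ge k^{-2}\mu([x]_k)$ for all large good $k$. For a large good $j$, define the \emph{level} of $z\in D$ as
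\[
\beta(z)=\mu\{x'\in M^+_{j'}:\ z\text{ is right of }s(x')\}\big/\mu(M^+_{j'}).
\]
Cross-cuts are null. Hence $\beta$ is continuous, constant on each cross-cut $s(\cdot)$ and zero on $s(x)$, and the levels of the members of $\cS_{j'}$ are dense in $[0,1]$. A point whose level is smaller than that of such a cross-cut is left of it, and a point whose level is larger is right of it. With $\theta=c/\log L$, estimate \eqref{eq:mass} gives, for connected $X\subset B$,
\begin{equation}\label{eq:holder}
\osc_{\pi X}\beta\le Cj'^{\,2}(\diam f^{j'}X)^\theta\le e^{o(j)}(\diam f^jX)^\theta.
\end{equation}
Thus the level is H\"older continuous upstairs, however irregular $\pi$ may be.

Put $\kappa=\chi/(2\log L)$, $\eta=\min\{\theta\chi/4,\ c\kappa/10\}$ and $\epsilon=e^{-\theta\chi j/2}$. Let $\phi(t)$ be the value of $\beta\circ\pi$ at the bottom of the column over $t$. Divide $[-1,1]$ into $N=\lceil e^{\eta j}\rceil$ equal \emph{cells}. By \eqref{eq:holder}, for large $j$ we have $|\beta\circ\pi-\phi(t)|\le\epsilon$ on the column over $t$, and $\phi$ oscillates by less than $0.1$ on each cell.

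As $N\epsilon\to0$, we can choose $s_a,s_b\in\cS_{j'}$ whose levels $a\in(0.2,0.3)$ and $b\in(0.7,0.8)$ are more than $10\epsilon$ away from the maximum and the minimum of $\phi$ on every cell. Consequently:
\begin{equation}\label{eq:generic}
\text{if $|\phi-a|\le10\epsilon$ somewhere on a cell, then $\phi<a-10\epsilon$ somewhere on that cell.}
\end{equation}
The symmetric statement holds at $b$. Let $U$ be the closed strip in $D$ between $s_a$ and $s_b$. A \emph{crossing} is a subarc of $\gamma_j$ that joins $s_a$ to $s_b$ through the interior of $U$. The same construction with $M_{j'}^-$ gives a strip $U^-$ left of $s(x)$.

\subsection{Absence of pleats}
Consider the property
\[
P(j):\quad\text{every member of $\cS_{j'}$ separates the two endpoints of $\gamma_j$.}
\]

\begin{lemma}\label{lem:one}
For a.e.\ $x\in G$ and all large good $j$ satisfying $P(j)$, the arc $\gamma_j$ has exactly one crossing of $U$. The same holds for $U^-$.
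\end{lemma}

\begin{proof}
Let $\sigma_1,\dots,\sigma_q$ be the crossings, in order from the left endpoint of $\gamma_j$. The odd ones run from $s_a$ to $s_b$. We will join consecutive crossings by paths that stay small for longer and longer in the past.

\step{Step 1: heights.}
Choose parameters $t_-,t_+$ at which the row of $x$ is mapped to the left and right endpoints of $\gamma_j$. By symmetry, assume $t_-<t_+$. By $P(j)$, $\phi(t_-)\le\epsilon$ and $\phi(t_+)\ge1-\epsilon$. Let $t^*$ be the last parameter in $[t_-,t_+]$ with $\phi(t^*)=a+3\epsilon$.

The column over $t^*$ is mapped to levels in $[a+2\epsilon,a+4\epsilon]$. Over $[t^*,t_+]$, every row is mapped to the right of $s_a$. By \eqref{eq:generic}, $\phi$ falls below $a-10\epsilon$ in the cell of $t^*$, necessarily before $t^*$. So in every row, $t^*$ lies in an interval that is mapped to a path from $s_a$ to $s_b$ through the interior of $U$. The position along $s_a$ of the initial point of this path is the \emph{height} of the row. For the row of $x$, the path runs over one of the $\sigma_k$.

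The first parameter in $[t_-,t_+]$ where $\phi=b-3\epsilon$ defines a second height in the same way, measured along $s_b$.

Let $K\subset U$ be a connected set containing all the crossings. We call $K$ \emph{framed at depth $i$} if, for each of the two heights, there are two rows in $R_{i,j}$ whose images miss $K$, one higher and one lower than the row of $x$.

\step{Step 2: joining the crossings.}
Suppose that some $K$ is framed at depth $i$. We claim that each $\sigma_k$, $k<q$, is joined to $\sigma_{k+1}$ by an arc $\lambda_k$ such that:
\begin{enumerate}[\rm(i)]
\item $\lambda_k$ is contained in the image of the intersection of $R_{i,j}$ with one of the two columns of Step~1;
\item each point of $\lambda_k$ lies on the image of an $i$-short row, and this image meets $\gamma_j$.
\end{enumerate}
We treat odd $k$; for even $k$, exchange left and right. Let $\ell$ be the subarc of $\gamma_j$ from the start of $\sigma_k$ to the end of $\sigma_{k+1}$. Its ends are on $s_a$ and the rest is right of $s_a$. With a subarc of $s_a$, it bounds a Jordan domain $\Omega$ right of $s_a$.

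First, the column over $t_+$ is mapped outside $\overline\Omega$. Indeed, $\partial\Omega\subset\Xi_j$, so by \eqref{eq:small} the curve $F^j\partial\Omega$ lies in a small disc around $F^jy$. The images under $\pi f^j$ of the columns over $t_-$ and $t_+$ are at distance at least $r_0/2$ from $F^jy$. The complement of the small disc is connected, so these two columns are mapped to the same side of $\partial\Omega$. The column over $t_-$ is mapped to the left of $s_a$, hence outside $\overline\Omega$.

Second, the part $\ell'$ of $\ell$ between $\sigma_k$ and $\sigma_{k+1}$ has level greater than $a+4\epsilon$. It is the image of a parameter interval in the row of $x$, whose ends are mapped to $s_b$. A point of level at most $a+4\epsilon$ would come from a cell contained in this interval. By \eqref{eq:generic}, $\ell'$ would then pass to the left of $s_a$, which is impossible.

Now take the two framing rows for the first height. Their paths across $U$ miss $K$. Since $K$ is connected, one path is above all the crossings and the other is below all of them. The piece of the column over $t^*$ between these rows is therefore mapped to a path in the interior of $U$ that meets every crossing. It contains an arc $\lambda_k$ from $\sigma_k$ to $\sigma_{k+1}$ running between them. This gives (i).

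The arc $\ell'$ misses $\lambda_k$, by the comparison of levels. So it misses the boundary of the quadrilateral formed by $s_a,\sigma_k,\lambda_k,\sigma_{k+1}$. As $\ell'$ has a point on $s_b$, it is outside this quadrilateral. The quadrilateral is therefore contained in $\overline\Omega$, and so is $\lambda_k$.

Finally, lift a point of $\lambda_k$ to the column over $t^*$ in $R_{i,j}$. Follow the $i$-short row through the lift from $t^*$ to $t_+$. Its image starts in $\overline\Omega$, ends outside, and avoids $s_a$. So it meets $\ell$, which proves (ii).

\step{Step 3: depth zero.}
Fix $z^\pm\in V^s(x)$ whose images lie on either side of $y$ along $s(x)$. As $j\to\infty$, the images of the $0$-short rows through $z^\pm$ shrink to $\pi z^\pm$, and $\gamma_j$ shrinks to $y$. By (a) and (b), $s_a$ and $s_b$ converge to $s(x)$ as parametrized arcs. Let $K$ be the union of the crossings with the smallest subarc of $s_a$ meeting all of them. It shrinks to $y$. For large $j$, these two rows frame $K$ at depth $0$.

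\step{Step 4: increasing the depth.}
We first produce many higher and lower rows. The data $R_j,\beta,\phi,s_a,s_b$ can be chosen to depend only on $j,j'$ and the atom $\cP^+(x)$. Given these data, there are at most $4N$ possible height functions, because $t^*$ is the first or the last point of its cell where $\phi=a+3\epsilon$, and similarly at $b$.

Work with the measure $\mu_x^+$. Apply \eqref{eq:quant} to each of these functions, and to its negative, on each set $[\,\cdot\,]_{-i}\cap f^iG$. The sum of $8Ne^{-2\eta(i+j)}$ over $i\ge1$, $j\ge1$ and $j'\le2j$ is finite. So for a.e.\ $x$, all large good $j$, all good $-i<0$ and both heights,
\begin{equation}\label{eq:high}
\mu_x^+\{x'\in[x]_{-i}\cap f^iG:\ \text{the row of $x'$ is at least as high as that of $x$}\}\ge e^{-2\eta(i+j)}\mu_x^+([x]_{-i}).
\end{equation}
The same holds with ``low'' in place of ``high''.

Suppose that some set is framed at depth $i$. Let $K_i$ be the union of the $\sigma_k$ and the $\lambda_k$. For $i\le t\le i+\kappa(i+j)$, the image of an $i$-short row under $f^{-t}$ has diameter at most $Ce^{-\chi(i+j)/2}$. By (c), the sets $F^{-t}\gamma_j$, $t\ge0$, are uniformly small for large $j$, and so are the backward iterates of the image of the row of any $x'\in\cP^+(x)$. Hence (ii) shows that
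\begin{equation}\label{eq:K}
F^{-t}K_i\text{ is within $\delta/2$ of }F^{-t}y\qquad\text{for }i\le t\le i+\kappa(i+j).
\end{equation}

Let $-i_1$ be the good time preceding $-i$, and put $n=\lfloor\kappa(i+j)/2\rfloor$. For large $j$, independently of $i$, we have $i_1-i\le\kappa(i+j)/4$ and $Ce^{-cn}<e^{-2\eta(i_1+j)}$. Compare \eqref{eq:high} at depth $i_1$ with Lemma~\ref{lem:spread}(2). We find $x'\in\cP^+(x)\cap[x]_{-i_1}$ whose row is at least as high as that of $x$, and such that $d(F^{-t}\pi x',F^{-t}y)\ge\delta$ for some $t\in[i_1,i_1+n)$. By \eqref{eq:K}, the image of this row misses $K_i$. In particular the row is strictly higher. The other three rows are obtained in the same way, so $K_i$ is framed at depth $i_1$.

\step{Step 5: conclusion.}
By induction, Step~2 applies at every good depth $i$. Suppose $q>1$. By (i), the arcs $\lambda_1$ have diameter tending to $0$ as $i\to\infty$, and their levels are in $[a+2\epsilon,a+4\epsilon]$. So $\sigma_1$ and $\sigma_2$ have a common point in the interior of $U$. This is impossible, because $\gamma_j$ is an arc.
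\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cross}]
We first find large times satisfying $P(j)$. Put $t_0=\mu(G)^2/4$. By ergodicity, $\limsup\mu(G\cap f^{-j}G)\ge4t_0$. By \eqref{eq:quant}, a set of $x\in G$ of measure at least $2t_0$ therefore has infinitely many good $j$ with $\mu(M_j^\pm)\ge t_0\mu([x]_j)$ for both signs.

For large such $j$, \eqref{eq:small} and \eqref{eq:mass} give $x^\pm\in M_j^\pm$ with $s(x^\pm)\cap\Xi_j=\emptyset$. So $\Xi_j$ lies strictly between these two cross-cuts, and $\gamma_j$ meets both. The components of $\gamma_j\setminus w_j$ miss the members of $\cS_{j'}$. Thus one component is left of all of them and the other is right of all of them. This is $P(j)$.

Next assume $P(j)$, with $j$ large. Let $s^-$ and $s^+$ be the sides of $U^-$ and $U$ nearest to $s(x)$. By Lemma~\ref{lem:one}, $\gamma_j$ crosses each strip once. Both crossings belong to $\gamma_{j'}$, since this subarc meets every member of $\cS_{j'}$. Before the first crossing, $\gamma_j$ stays left of $s^-$. After the second, it stays right of $s^+$. Therefore
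\[
\gamma_j\cap s(x)\subset\gamma_{j'},
\]
and the endpoints of $\gamma_{j'}$ are left of $s^-$ and right of $s^+$ respectively.

Let $j''=(j')'$. By \eqref{eq:holder}, the level on $\pi R_{j''}$ is at most $Cj'^{\,2}e^{-\theta\chi\sqrt{j'}}<0.1$. The same holds for the level used to define $U^-$. So all members of $\cS_{j''}$ lie between $s^-$ and $s^+$, and $P(j')$ holds.

By induction, $\gamma_j\cap s(x)=\{y\}$. The endpoints of $\gamma_j$ are on opposite sides of $s(x)$.
\end{proof}

\subsection{Puzzle pieces}
Enumerate the saddle orbits $O_1,O_2,\dots$ of $f$. Define the compact sets
\[
\Gamma^s_m=\pi\bigcup_{l\le m}f^{-m}W^s_{\rm loc}(O_l),\qquad \Gamma^u_m=\pi\bigcup_{l\le m}f^{m}W^u_{\rm loc}(O_l).
\]
They are forward and backward invariant respectively, and they are $\bmu$-null. Let $\cQ_m$ be the partition into components of $Z\setminus(\Gamma^s_m\cup\Gamma^u_m)$.

\begin{corollary}\label{cor:puzzle}
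For $\bmu$-a.e.\ $y$, $\diam\cQ_m(y)\to0$. If $\rho_*\bmu$ is non-atomic, then $\rho^{-1}(\rho y)=\{y\}$ almost everywhere.
\end{corollary}

\begin{proof}
Let $x$ be a typical point given by Proposition~\ref{prop:cross}. By the Schoenflies theorem, there is a chart centred at $y=\pi x$ in which $s(x)$ and $u(x)$ are the coordinate axes. By \eqref{eq:quant}, each $[x]_j$ contains points whose cross-cuts $s(\cdot)$ lie strictly on either side of $s(x)$. The same holds for $[x]_{-i}$ and $u(\cdot)$.

For large $i,j$, the four corresponding plaques bound a small quadrilateral near $x$. Replace them by nearby pieces of invariant manifolds of saddles. The images of the four sides lie successively in the four open half-planes of the chart. They form an arbitrarily small loop, in some $\Gamma^s_m\cup\Gamma^u_m$, that winds around $y$. So $\diam\cQ_m(y)\to0$ on a set of positive measure. This property is invariant, hence it holds almost everywhere.

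Each $\rho(\Gamma^s_m\cup\Gamma^u_m)$ lies in finitely many stable and unstable sets, so it is $\rho_*\bmu$-null. A typical fibre of $\rho$ is connected, and is therefore contained in every $\cQ_m(y)$.
\end{proof}

\section{Proof of Theorem \ref{thm:B}}\label{sec:B}

Put $h=\htop(g)$.

\subsection{Passages}
Following \cite{LT}, we record only topological crossings. A \emph{passage} from a box $B$ to a box $B'$ is a pair $(X,n)$, with $n\ge1$ and $X\subset B\cap f^{-n}B'$ compact, with the following property. Every path in $B$ joining its vertical sides has a subpath in $X$ whose image under $f^n$ joins the vertical sides of $B'$. Branches are passages, and passages compose by $(X,n)(X',n')=(X\cap f^{-n}X',n+n')$.

\begin{lemma}\label{lem:kraft}
If $(X_l,n_l)$ are passages from $B$ to itself and the sets $\Pi X_l$ are disjoint, then $\sum_le^{-hn_l}\le1$.
\end{lemma}

\begin{proof}
We may assume that the family is finite. Then the $\Pi X_l$ are at mutual distance at least some $d>0$. Every word in the passages is realized by an orbit. Distinct words of total duration $n$ give $(n,d)$-separated points of $Y$. If the sum exceeded $1$, the number of such words would grow at an exponential rate larger than $h$.
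\end{proof}

The next lemma adapts the quadrilateral argument of \cite{BCS,LT}.

\begin{lemma}\label{lem:passage}
Let $(B,\Lambda)$ and $(B',\Lambda')$ be boxes for $\mu$ and $\mu'$. There is a passage from $B$ to $B'$ in each of the following cases.
\begin{enumerate}[\rm(1)]
\item For some $n\ge0$, $x\in\Lambda$ and $x'\in\Lambda'$, the curve $f^nV^u(x)$ contains an arc in $\operatorname{int}B'$ with endpoints on opposite sides of $V^s(x')$.
\item $\mu$ and $\mu'$ are supported on a common $\omega$-limit set.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take a branch of $B'$ around $V^s(x')$ so thin that it misses the endpoints of the arc. Then take a branch of $B$ whose image is a sufficiently thin strip around $V^u(x)$. Any path across this strip has a subpath which $f^n$ maps across the branch of $B'$. Compose.

(2) Suppose that (1) fails. By iterating one branch in each box, we find $d>0$ with the following property. All forward images of a horizontal graph in $B$, and all backward images of a vertical graph in $B'$, have diameter greater than $d$. By \eqref{eq:quant}, typical points lie in arbitrarily small quadrilaterals bounded by typical plaques. Let $Q\subset B$ be such an open quadrilateral around a typical point, with $\diam Q<d$. Then $\diam f^nQ>d$ for large $n$.

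For $n\ge0$, each component of $f^n(\partial^uQ)\cap\operatorname{int}B'$ meets at most two stable plaques, since (1) fails. Also, stable sets are $\mu'$-null. So a typical stable plaque of $B'$, without its endpoints, misses every $f^n\partial Q$. By the choice of $d$ it is not contained in $f^nQ$, so it misses $f^n\overline Q$. Moreover, a typical unstable plaque of $B'$ misses every $f^n\partial^uQ$.

Take three strictly nested quadrilaterals $Q'_1,Q'_2,Q'_3$ of diameter less than $d$, bounded by such plaques, around a point of $\supp\mu'$. For arbitrarily large $n$, the set $f^nQ$ meets the innermost one. It then meets each $\partial Q'_l$ without containing it. So $f^n\partial Q$ meets each $\partial Q_l'$, and it can only do so along $f^n\partial^sQ$. The latter consists of two arcs whose diameters tend to $0$. They cannot meet three fixed disjoint compact sets.
\end{proof}

\subsection{The structure of an MME}
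We use Berbee's theorem \cite{Be}, as stated in \cite[Section 4]{Br}. For a stationary ergodic process, let $b(n)$ be the total variation distance between the joint law of the past up to time $-n$ and the future from time $n$, and the product of their laws. Then $b(n)\to1-1/p$ for some $p\in\mathbb N\cup\{\infty\}$. If $p$ is finite, the tail field consists of $p$ cyclically permuted atoms, and on each atom the process of $p$-blocks is weak Bernoulli.

\begin{proposition}\label{prop:mme}
Let $\nu$ be an ergodic MME of $g$ and $\mu$ an ergodic lift of $\nu$ to $S$.
\begin{enumerate}[\rm(1)]
\item There are boxes $(B,\Lambda)$ for $\mu$, of arbitrarily small size, with the following property. For each $\Lambda'\subset\Lambda$ of positive measure there is $c_0>0$ such that, for infinitely many $n$, one can find at least $c_0e^{nh}$ points $x\in\Lambda'\cap f^{-n}\Lambda'$ with disjoint sets $\Pi R_n(x)$.
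\item $\nu$ is Bernoulli up to a period.
\end{enumerate}
\end{proposition}

\begin{proof}
By Corollary~\ref{cor:puzzle}, $(F,\bmu)$ is isomorphic to $(g,\nu)$, so it has entropy $h$. Apply Lemma~\ref{lem:arcs} again, to a subset of the set in Proposition~\ref{prop:cross} and with a smaller disc. We obtain $D$ and a compact set $A=\pi(E)$ of positive measure such that, for $y\in A$, the cross-cuts $s(y)$ and $u(y)$ meet only at $y$ and cross there.

By Corollary~\ref{cor:puzzle}, after shrinking $E$ we may assume that $\rho^{-1}(\rho y)=\{y\}$ on $A$. We may also assume that one set $\Gamma=\Gamma_m^s$, disjoint from $A$, meets each $u(y)$ on both sides of $y$. Let $J(y)$ be the component of $y$ in $u(y)\setminus\Gamma$. Along one arc $J$, the points $y\in A$ are ordered in the same way as the cross-cuts $s(y)$, up to reversal.

\step{Step 1: an increasing partition.}
We follow the construction of Ledrappier \& Strelcyn \cite{LS}. The arcs $J(y)$ and the complement of their union form a measurable partition $\zeta$ of $Z$. Put $\xi=\bigvee_{n\ge0}F^n\zeta$ and $\xi_n=F^{-n}\xi$.

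For $n\ge0$, the arc $F^{-n}J(y)$ misses $\Gamma$ and lies in an unstable set without triods. So if it meets some $J(y')$, it is contained in it. Thus each $J(y)$ is an atom of $\xi$. By (c), the partitions $\xi_n$ increase to the partition into points. Let $\bmu_y$ be the conditional measures of $\xi$, and put
\[
I_n(y)=-\log\bmu_y(\xi_n(y))=\sum_{k<n}I_1(F^ky).
\]

Take any box with $\pi(\Lambda)\subset A$ and $\pi(B)\subset D\setminus\Gamma$. Then $\pi(\cP^-(x))\subset\xi(\pi x)$. This is clear on $\Lambda$, and follows elsewhere by iterating to the next visit to $\Lambda$. By Lemma~\ref{lem:spread}(2), the measures $\bmu_y$ are non-atomic. If $\cQ$ is a finite partition coarser than $\xi_k$, then Lemma~\ref{lem:spread}(1) and Fatou's lemma give
\[
(n+k)\int I_1\,d\bmu=H_{\bmu}(\xi_{n+k}\mid\xi)\ge H_\mu(\pi^{-1}\cQ_0^{n-1}\mid\cP^-)\ge nh_{\bmu}(F,\cQ)-o(n).
\]
Hence $\int I_1\,d\bmu\ge h$.

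\step{Step 2: separating branches.}
By non-atomicity and martingale convergence, there are $A_1\subset A$ of positive measure, $r,t>0$ and $n_0$ such that, for $y\in A_1$ and $n\ge n_0$:
\begin{itemize}
\item each component of $J(y)\setminus\{y\}$ has $\bmu_y$-mass greater than $t$ at distance at least $3r$ from $y$;
\item $\bmu_y(\xi_n(y)\setminus A)<t\,\bmu_y(\xi_n(y))$.
\end{itemize}
Increase $n_0$ so that all $F^ns(\cdot)$, $n\ge n_0$, have diameter less than $r$. Choose an arbitrarily small box with $\pi(\Lambda)\subset A_1$, such that $\widehat B=\rho^{-1}\Pi B$ lies in $D$ and has diameter less than $r$. This is possible because the fibres of $\rho$ through $A$ are points.

Let $x,f^nx\in\Lambda$, with $n\ge n_0$, and put $y=\pi x$. The arc $\xi_n(y)=F^{-n}J(F^ny)$ contains points $y^\pm\in A$, on either side of $y$, with $d(F^ny^\pm,F^ny)\ge3r$. The cross-cuts $s(y^\pm)$ miss $F^{-n}\widehat B$. Therefore
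\begin{equation}\label{eq:between}
\text{every connected subset of $\widehat B\cap F^{-n}\widehat B$ containing $y$ lies between $s(y^-)$ and $s(y^+)$.}
\end{equation}
This applies to $\widehat R_n(x)=\rho^{-1}\Pi R_n(x)$, which is connected since $\rho$ is monotone. Consequently, if such returns $(x_l,n_l)$ give disjoint subarcs $\xi_{n_l}(\pi x_l)$ of one arc $J$, then the sets $\Pi R_{n_l}(x_l)$ are disjoint. By Lemma~\ref{lem:kraft}, $\sum e^{-hn_l}\le1$.

\step{Step 3: counting.}
Fix $v>0$. In one arc $J$, consider the atoms $\xi_n(\pi x)$ as in Step~2 for which $I_n(\pi x)\ge nh+v$. They are nested or disjoint. Applying Step~2 to the maximal ones shows that their union has conditional measure at most $e^{-v}$. Hence
\[
\Psi(x)=\sup\{I_n(\pi x)-nh:\ n\ge0,\ f^nx\in\Lambda\}
\]
is finite almost everywhere on $\Lambda$. By the ergodic theorem and Step~1, $\int I_1\,d\bmu=h$.

Let $T=f^\tau$ be the first return map to $\Lambda$. The function $\varphi=I_\tau\circ\pi-h\tau$ is integrable with zero mean, and $\Psi-\Psi\circ T-\varphi\ge0$. Since $\Psi\ge0$, the $k$-th Birkhoff sum of this nonnegative function is at most $\Psi+o(k)$. So the function vanishes, and
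\begin{equation}\label{eq:cob}
I_n(\pi x)-nh=\Psi(x)-\Psi(f^nx)\qquad\text{whenever }x,f^nx\in\Lambda.
\end{equation}

Given $\Lambda'$, shrink it so that $\Psi\le C$ on it. For infinitely many $n$ we have $\mu(\Lambda'\cap f^{-n}\Lambda')\ge\mu(\Lambda')^2/2$. Then $\pi(\Lambda'\cap f^{-n}\Lambda')$ has at least this conditional measure in some arc $J$. By \eqref{eq:cob}, it meets at least $c_0e^{nh}$ atoms of $\xi_n$ in $J$. With Step~2, this proves (1).

\step{Step 4: product structure.}
Now put $\beta(z)=\bmu\{y\in A:z\text{ is right of }s(y)\}$. This function is continuous on $D$ and monotone on each $A\cap J$. It sends $\bmu|_A$ to Lebesgue measure on an interval. Its value determines $s(y)$, except for countably many values. Let $\Delta_n(y)$ be the smallest closed interval containing $\beta(A\cap\xi_n(y))$.

Keep $\Lambda'$ as above and put $\epsilon=\mu(\Lambda')^2/4$. For $n\ge n_0$, let $X_n$ be the set of $x\in\Lambda'\cap f^{-n}\Lambda'$ with $|\Delta_n(\pi x)|<\epsilon e^{-nh}$. Take a maximal family of points $x_l\in X_n$ with disjoint sets $\widehat R_n(x_l)$. By Lemma~\ref{lem:kraft} it has at most $e^{nh}$ members. For each $x\in X_n$, the set $\widehat R_n(x)$ meets some $\widehat R_n(x_l)$. Applying \eqref{eq:between} to their union gives $\beta(\pi x)\in\Delta_n(\pi x_l)$. Thus $\mu(X_n)\le\epsilon$.

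It follows that a set of points of positive measure belongs to $(\Lambda'\cap f^{-n}\Lambda')\setminus X_n$ for infinitely many $n$. Let $A'\subset A$ be its image. By \eqref{eq:cob}, there is $C'\ge1$ such that each $y\in A'$ lies in arbitrarily small arcs $\xi_n(y)$ with $\bmu_y(\xi_n(y))\le C'|\Delta_n(y)|$. Disjoint arcs in one $J$ give intervals with disjoint interiors. Given an open set $O\subset\mathbb R$, cover $A'\cap J\cap\beta^{-1}O$ by the maximal such arcs with $\Delta_n\subset O$. We get
\begin{equation}\label{eq:product}
\bmu_y(A'\cap\beta^{-1}O)\le C'|O|.
\end{equation}
This extends to Borel sets $O$. So the law of $(J(y),s(y))$ under $\bmu|_{A'}$ is at most $C'$ times the product of the law of $J$ under $\bmu|_{\bigcup J}$ and the law of $s$ under $\bmu|_A$.

\step{Step 5: the Bernoulli property.}
By Corollary~\ref{cor:puzzle}, there is an increasing generating sequence of finite partitions $\cQ_m'$, with $\cQ'_m$ coarser than $\cQ_m$. Fix $m$. For a.e.\ $y\in A$, the closure of $u(y)$ contains no periodic point, and its iterates miss $\Gamma^u_m$. It also misses $F^n\Gamma_m^s$ for large $n$, as these sets shrink to finitely many periodic points. So, for large $n$, the $\cQ'_m$-name up to time $-n$ is constant on $u(y)$. Likewise the name from time $n$ on is constant on $s(y)$.

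Let $A'_n$ be the subset of $A'$ where both statements hold. By Step~4, the law of the two names under $\bmu|_{A'_n}$ is at most $C'$ times the product of their laws under $\bmu$. It is also at most their joint law under $\bmu$. Hence $\lim b(n)\le1-\bmu(A')/C'$.

By Berbee's theorem, the process has a period $p_m\le C'/\bmu(A')$, and it is weak Bernoulli on each cyclic piece. As $p_m$ divides $p_{m+1}$, the periods are eventually equal to some $p$. On each piece, $F^p$ is an increasing limit of Bernoulli factors, hence is Bernoulli \cite{O}. By Ornstein's isomorphism theorem, an ergodic system with this property is a Bernoulli shift times a $p$-cycle (see \cite{S2}).
\end{proof}

\subsection{Switching between measures}

\begin{lemma}\label{lem:switch}
Let $\nu$ be an ergodic MME and $\nu'$ an ergodic measure of positive entropy. Suppose that they have ergodic lifts $\mu,\mu'$ with boxes joined by passages in both directions. Then $\supp\nu'\subset\supp\nu$. If $\nu'$ is an MME, then $\nu'=\nu$.
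\end{lemma}

\begin{proof}
By Lemma~\ref{lem:passage}(2), any two boxes of the same measure are joined by passages. So we may choose the boxes $B,B'$ freely. Let $(X,k)$ and $(X',k')$ be passages from $B$ to $B'$ and back.

Suppose that $\nu'\ne\nu$ is an MME. Choose a continuous $\psi$ on $Y$ with $\int\psi\,d\nu=0$ and $\int\psi\,d\nu'=1$. Take boxes as in Proposition~\ref{prop:mme}, so small that $\psi\circ\Pi$ varies by less than $0.1$ on each iterate of a branch up to its return. Restrict to subsets of $\Lambda$ and $\Lambda'$ on which the Birkhoff averages converge uniformly.

Given $m$, Proposition~\ref{prop:mme}(1) provides lengths $n_1\ll\dots\ll n_m\ll n'$ and families of branches $\mathcal F_1,\dots,\mathcal F_m$ of $B$ and $\mathcal F'$ of $B'$ with these lengths. Within each family the images in $Y$ are disjoint. Moreover $\#\mathcal F_l\ge c_0e^{n_lh}$ and $\#\mathcal F'\ge c_0e^{n'h}$, with $c_0$ independent of $m$. Form all the compositions
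\[
(R,n_l)\,(X,k)\,(R',n')\,(X',k'),\qquad R\in\mathcal F_l,\quad R'\in\mathcal F',\quad l\le m.
\]
For fixed $l$, their images in $Y$ are disjoint. For $l<l'$, the average of $\psi$ over the first $n_{l'}$ iterates is above $0.7$ for index $l$ and below $0.3$ for index $l'$. So all the images are disjoint. Lemma~\ref{lem:kraft} gives $mc_0^2e^{-h(k+k')}\le1$, which fails for large $m$.

Now suppose that $\supp\nu'\not\subset\supp\nu$. Choose $B'$ with $\Pi B'$ disjoint from $\supp\nu$. Choose $B$ so small that the image in $Y$ of each branch avoids $\Pi B'$ up to its return. Use the compositions $(R,n_l)(X,k)(X',k')$ with $R\in\mathcal F_l$. At time $n_l+k$, those of index $l$ are in $\Pi B'$, while those of larger index are not. This gives $mc_0e^{-h(k+k')}\le1$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The entropy $h$ is finite, so almost all ergodic components of an MME are MMEs.

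(1) The Bernoulli statement is Proposition~\ref{prop:mme}(2). Choose an ergodic lift and a box for each ergodic MME. Suppose that there are uncountably many. By separability, the embedding of one of these boxes is a uniform limit of the embeddings of others. Two sufficiently close boxes satisfy Lemma~\ref{lem:passage}(1) in both directions, with $n=0$. This contradicts Lemma~\ref{lem:switch}.

(2) There is a transitive compact set $K=\omega(x_0)\subset S$ with $\Pi(K)=Y$ \cite[Lemma 4.1(1)]{CGLT}. Every ergodic measure of $g$ has an ergodic lift to $K$. Apply Lemmas~\ref{lem:passage}(2) and \ref{lem:switch}.

(3) If the period were $p>1$, then $g^p$ would have $p$ ergodic MMEs. This contradicts (2) for $g^p$.

(4) We may assume that $r$ is finite and, reversing time if necessary, that $\lambda_{\min}(f)=\lambda(f)$. Take ergodic measures $\mu_k$ on $K$ whose images have entropy tending to $h$. Passing to a subsequence, assume that they converge. Fix $a$ with $\lambda(f)/r<a<h$.

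By the Main Theorem of \cite{Bu}, along a further subsequence the limit can be written as a convex combination $t\mu'+(1-t)\mu''$ of invariant measures, with
\[
\limsup h_{\mu_k}(f)\le th_{\mu'}(f)+(1-t)a.
\]
So $t>0$ and $h_{\mu'}(f)\ge h$. Thus $K$ carries an ergodic measure $\mu$ with $h_\mu(f)\ge h$.

Ergodic measures with entropy above $\lambda_{\min}(f)/r$, carried by a common transitive compact set, are homoclinically related \cite[Section 6]{BCS}. So $\mu$ lies in the homoclinic class of $\mu_k$ for large $k$.

Write $\Pi=\Pi_2\circ\Pi_1$, where $\Pi_1$ collapses the components of the fibres. Then $\Pi_1$ is a monotone semiconjugacy, under which this class has infinite image. By \cite[Corollary 3.2]{CGLT}, which holds for $C^{1+\alpha}$ maps, $\Pi_1$ preserves the entropy of the non-atomic hyperbolic ergodic measures on such a class. The map $\Pi_2$ is countable-to-one, so it preserves entropy too. Hence $\Pi_*\mu$ has entropy at least $h$.
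\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:A}

By \cite{GT}, the essential factor $g$ is a topologically mixing monotone factor of $F$, and every nonempty open set contains a topological horseshoe for a power of $g$. So $\htop(g)>0$, and the supports of the ergodic measures of positive entropy have dense union. Items (2) and (3) of Theorem~\ref{thm:B} give uniqueness, full support and the Bernoulli property. Item (4), with $f=F$ and $\pi=\mathrm{Id}$, gives existence.\qed

\section{Two examples}\label{sec:examples}

\subsection*{A surface factor with entropy in its fibres}
For even $d$, let $\theta_{d,0},\dots,\theta_{d,d-1}$ be the inverse branches, from left to right, of the map of $[0,1]$ that fixes $0$ and has $d$ full laps of slope $\pm d$. The \emph{tight horseshoe} $F_d$ is given on the unit square by
\[
(\theta_{d,i}(s),t)\mapsto(s,\theta_{d,i}(t)),
\]
after making the boundary identifications that turn this formula into a homeomorphism. The resulting space $Z_d$ is a sphere, and $F_d$ is a factor of a $C^\infty$ Smale horseshoe map with $d$ legs \cite{dC}. It is also coded by the full shift $\Sigma_d$, injectively outside the sequences that are eventually $0$ in the past or in the future.

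Let $q\ge3$ be odd. There is a continuous map $\phi$ of $[0,1]$, fixing $0$ and $1$, with
\[
\phi\circ\theta_{2q,i}=\theta_{2,\lfloor i/q\rfloor}\circ\phi\qquad(0\le i<2q).
\]
Indeed, the parity of $q$ makes the pieces match, and $\phi$ is the fixed point of a contraction. The map $\phi\times\phi$ intertwines the formulas for $F_{2q}$ and $F_2$, so it induces a semiconjugacy $p:Z_{2q}\to Z_2$. In symbols, $p$ is the projection $\Sigma_2\times\Sigma_q\to\Sigma_2$. Its typical fibres are Cantor sets, and the MME of $F_{2q}$ loses entropy $\log q$. So the conclusions of \cite{CGLT} about singleton fibres and unique lifts do not extend to the setting of Theorem~\ref{thm:B}.

\subsection*{A factor with several MMEs}
An intermediate factor of $p$ shows that some hypothesis on $Y$ or on $\Pi$ is needed.

\begin{proposition}\label{prop:two}
Some $C^\infty$ diffeomorphism of the sphere has a topologically mixing factor with positive entropy and at least two ergodic MMEs.
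\end{proposition}

\begin{proof}
Let $m_1\ne m_2$ be non-atomic ergodic measures on $\Sigma_2$. Both are equilibrium states of some continuous potential \cite[Corollary 3.17]{R}. After adding a constant, write this potential as $\psi\log q$, with $q$ odd and $0<\psi<1$.

We construct an open set $O\subset\Sigma_2$ with $m(O)\le\int\psi\,dm$ for every invariant $m$, and with equality for $m_1$ and $m_2$. Start with $O_0=\emptyset$. Suppose that $O_k$ is clopen and that $\psi-1_{O_k}$ has positive integral for all invariant measures. Its Birkhoff sums grow uniformly linearly, so they are bounded below by some $-C$.

Take a very tall clopen Rokhlin tower that nearly exhausts $m_1$ and $m_2$. Cut its base into small clopen sets. In each column, add levels to $O_k$ until the sum of $\psi-1_{O_{k+1}}$ along the column lies in $[C+1,C+3]$. All the integrals of $\psi-1_{O_{k+1}}$ are still positive, and those for $m_1,m_2$ are as small as we wish. Put $O=\bigcup O_k$.

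Write $O$ as a union of cylinders that specify the coordinate $0$. Let $O'\subset Z_2$ be the union of the corresponding open rectangles. For $z\in Z_{2q}$, let $\iota(z)\in\{1,\dots,q\}$ be its $\Sigma_q$-symbol at time $0$. The discontinuities of $\iota$ are mapped by $p$ outside $O'$. So
\[
\Phi(z)=\iota(z)\,d(pz,Z_2\setminus O')
\]
is continuous. Let $Y$ be the factor of $F_{2q}$ generated by $p$ and $\Phi$. It is mixing.

Off the boundaries of the rectangles, a point of $Y$ records a sequence in $\Sigma_2$ and the $\Sigma_q$-symbols at its visits to $O$. Those boundaries carry only the fixed point, over which $Y$ has a single point. Over any other ergodic measure $m$, the largest entropy in $Y$ is therefore $h(m)+m(O)\log q$, attained by the image of the product of $m$ with the uniform Bernoulli measure. This quantity is maximal at both $m_1$ and $m_2$.
\end{proof}

\end{document}
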